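# Un-mixing in logarithmic time by smooth incompressible flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how long an incompressible flow needs to gather an arbitrary set, given at resolution $1/N$, into a slab, up to a fixed small error. For velocity fields bounded in $W^{s,p}$, with any $s\ge1$ and $p>1$, the optimal time is of order $\log N$. This holds in every dimension $d\ge2$, with periodic or no-slip boundary conditions. The earlier upper bounds were $(\log N)^{2-1/p}$ for $s=1$, due to Yao and Zlatoš, and a power of $N$ for $s>1$. For $1$-Lipschitz fields bounded in $C^s$ we also find the dependence on $s$: the optimal time is of order $s\log N$. The same construction realizes every permutation of the $N^d$ cells of the torus, with accuracy $1/N$, in time $O(\log^2N)$.

## Introduction

Let $\Omega$ be the torus $\mathbb T^d$ or the cube $(0,1)^d$, with $d\ge2$. A substance that occupies a set $A\subset\Omega$ and is stirred by a velocity field $u$ evolves according to

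$$
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \operatorname{div}u=0,\qquad \rho(0,\cdot)=\mathbf 1_A .
$$

Our fields are smooth in space and piecewise smooth in time. In the cube they have compact support, so they satisfy the no-slip condition. At time $t$ the substance occupies $\Phi_t(A)$, where $\Phi_t$ is the flow of $u$.

The *un-mixing problem* of Yao and Zlatoš [16] asks how quickly $A$ can be brought close to the slab $H_A=\{0<x_1<|A|\}$. After reversing time, it asks how quickly a slab can be stirred into a prescribed pattern.

Throughout, $N\ge2$ is a power of $2$, and the *$N$-cells* are the $N^d$ cubes of the grid of mesh $1/N$.

**Definition 1.** The *un-mixing time* $T(N,\kappa)$ of a class of velocity fields is the infimum of the times $T$ such that, for every union $A$ of $N$-cells, some field in the class satisfies $|\Phi_T(A)\,\triangle\,H_A|\le\kappa$.

A more demanding task is to prescribe the destination of each cell. We regard a permutation of the $N$-cells as a map of $\Omega$ that is a translation on each cell.

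**Definition 2.** Two maps $\Phi,\sigma:\Omega\to\Omega$ are *$\kappa$-close* if $|\Phi-\sigma|\le\kappa$ outside a set of measure at most $\kappa$.

For fixed $\kappa$, and under a bound on $u$ in $W^{s,p}$ that is uniform in time, the following is known.

* **(a)** For $s<1$, the un-mixing time is bounded independently of $N$ [16].
* **(b)** For $s=1$, Yao and Zlatoš [16] proved in the plane that $T(N,\kappa)\lesssim\kappa^{-1+1/p}(\log N)^{2-1/p}$. For $p>1$, the estimates of Crippa and De Lellis [7] give $T(N,\kappa)\gtrsim\log N$, which leaves a gap for every such $p$. At $p=1$ the analogous lower bound for mixing fails [5].
* **(c)** For $s>1$, which includes the palenstrophy constraint $s=p=2$, moving the cells directly costs a power of $N$. Crippa and Schulze [8] showed that flows of cellular type need polynomial time even to mix. Smooth flows can mix exponentially, as shown by Blumenthal, Coti Zelati and Gvalani [4], but this does not prescribe the resulting pattern. We know of no earlier subpolynomial bound for un-mixing in this range.
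* **(d)** Permutations of cells can be approximated by smooth incompressible flows; see Brenier and Gangbo [6]. Quantitative versions measure the cost by the kinetic energy; see Schiffer and Zizza [14] and the references there.

We close the gap in (b), and show that the answer is the same in (c):

$$
T(N,\kappa)\asymp\log N\qquad\text{for all } s\ge1,\quad 1<p\le\infty,\quad 0<\kappa\le 1/4 .
$$

The upper bound follows from a stronger statement. For every $s$, every permutation of the $N$-cells of the torus is $\kappa$-close to the flow of a field bounded in $C^s$, run for a time of order $s\log(1/\kappa)\log(N/\kappa)$ (Theorem 5 and Proposition 7). The factor $s$ cannot be improved (Theorem 9).

A field bounded in $C^s$ can depend on the individual cells only through motions of polynomially small size. We use such motions to store a yes-or-no instruction in the fine position of each particle. A hyperbolic map, iterated $O(s\log N)$ times, then turns the instruction into a displacement of order one.

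Three ingredients are borrowed. The routing uses the network of Beneš [2]. The hyperbolic map is the blown-up toral automorphism of Berger and Turaev [3], which builds on Katok [9] and Przytycki [13]; the amplification of small perturbations by hyperbolic dynamics also appears in [3]. The instruction is read by testing a bit of unknown value before and after flipping it, a device from reversible computation [1].

## 1. Routing of cells by switches

Let $s\ge1$ be an integer. An *$(s,M)$-flow of duration $T$* is the time-$T$ map of a divergence-free field with

$$
\|\nabla u(t,\cdot)\|_\infty\le1,\qquad \|u(t,\cdot)\|_{C^s}\le M\qquad\text{for } 0\le t\le T. \tag{1}
$$

These maps can be inverted and composed, and durations add under composition.

Let $E$ and $E+w$ be disjoint unions of $N$-cells. The *switch* $\sigma_{E,w}$ translates $E$ by $w$, translates $E+w$ by $-w$, and fixes all other points. The set $E$ is arbitrary, and the vector $w$ is common to all its cells. In this section we work under the following hypothesis, which is proved in Section 2.

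**Assumption 3.** For every compact $\Omega'\subset\Omega$ there are constants $C_0$ and $M_1,M_2,\dots$ with the following property. For all $s$, all $N$ and all $0<\delta\le1/2$, every switch of $N$-cells with $E\cup(E+w)\subset\Omega'$ is $\delta$-close to an $(s,M_s)$-flow of duration at most $C_0\,s\log(N/\delta)$.

The number of switches needed for a given accuracy does not depend on $N$.

**Lemma 4.** *For $0<\kappa\le1/2$, every permutation $\sigma$ of the $N$-cells is $\kappa$-close to a product of at most $C(d)\log(1/\kappa)$ switches of $N$-cells.*

*Proof.* We first recall Beneš's factorization. Every permutation of $\{0,1\}^D$ is a product of $2D-1$ permutations, which change only the digit in position $1,2,\dots,D,\dots,2,1$, respectively.

To see this, join the last $D-1$ digits of each word to the last $D-1$ digits of its image. This gives a $2$-regular bipartite multigraph. Colour its edges by $0$ and $1$ so that each vertex meets both colours. Now replace the first digit of each word by the colour of its edge, permute the remaining digits within each colour, and correct the first digit. Induction on $D$ handles the middle step.

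Let $L$ be the least power of $2$ with $L\ge\sqrt d/\kappa$. Put $K=\min(L^2,N)$ and $m=K^d=2^D$, so that $D\le C(d)\log(1/\kappa)$. Write an $N$-cell as $(j,y)$. Here $j\in\{0,1\}^D$ lists the binary digits of the $K$-cell containing it, and

$$
y\in G=\big(\mathbb Z/(N/K)\mathbb Z\big)^d
$$

is its position inside that $K$-cell. A permutation that changes only one given digit of $j$ is a switch. Applying Beneš's factorization for all $y$ at once, we find that

$$
\text{every permutation that preserves } y \text{ is a product of } 2D-1 \text{ switches.} \tag{2}
$$

This proves the lemma if $K=N$. Assume from now on that $K=L^2$.

Call the *destination* of an $N$-cell the $L$-cell that contains its image under $\sigma$. There are $J=L^d$ destinations, each assigned to a fraction $1/J$ of the cells. We first arrange that they are almost equally represented in most columns $\{(j,y):j\in\{0,1\}^D\}$. Given $v_2,\dots,v_D\in G$, set

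$$
\Theta(j,y)=\Big(j,\ y+(-1)^{j_1}\sum_{t=2}^D j_tv_t\Big).
$$

Write $j=(j_1,j')$. For $t\ge2$, let $I_{t,v}$ be the involution that exchanges $(0,j',y)$ with $(1,j',y+v)$ whenever $j_t=1$. It is a product of at most $2^d$ switches, one for each way in which the addition in $G$ wraps around. Since $\Theta$ is the product of the maps $I_{t,0}\circ I_{t,v_t}$, it is a product of at most $(2^d+1)D$ switches.

Choose $y,v_2,\dots,v_D$ independently and uniformly in $G$. For each $j$, the $G$-component of $\Theta^{-1}(j,y)$ is uniform. Two such components are independent if their words $j'$ differ, because their difference contains some $v_t$ with coefficient $\pm1$ and does not contain $y$.

Let $n_c(y)$ be the number of $j$ for which $\Theta^{-1}(j,y)$ has destination $c$. Its mean is $m/J$. Grouping the terms according to $j'$ writes it as a sum of uncorrelated variables with values in $\{0,1,2\}$, so its variance is at most $2m/J$. Therefore

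$$
\mathbb E\ \frac1{2m}\sum_c\Big|n_c(y)-\frac mJ\Big|\le\sqrt{\frac Jm}=L^{-d/2}\le\kappa .
$$

Fix $v_2,\dots,v_D$ for which the same bound holds on average over $y$.

Each column has exactly $m/J$ cells in every $L$-cell. After applying $\Theta$, we can therefore permute the column $y$ so that all but $\frac12\sum_c|n_c(y)-m/J|$ of its cells reach their destinations. By (2), doing this in all columns takes $2D-1$ switches. All but a fraction $\kappa$ of the cells have now reached their destinations, and each destination has diameter at most $\kappa$. ∎

Let $\sigma_1,\dots,\sigma_r$ be the switches given by the lemma, with $r=\lceil C(d)\log(1/\kappa)\rceil$ (some may be trivial). On the torus we take $\Omega'=\Omega$.

In the cube we take $\Omega'=[\gamma,1-\gamma]^d$ with $\gamma=\kappa/(8dr)$. We refine the grid so that $N\ge1/\gamma$, and delete from each switch the pairs of cells that are not both contained in $\Omega'$. This changes each switch on a set of measure at most $8d\gamma$, and hence the product on a set of measure at most $\kappa$.

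Let $\Psi_i$ be the flow, $\delta$-close to $\sigma_i$, provided by Assumption 3. For $x\in\Omega$ set

$$
x_i=\Psi_i\circ\dots\circ\Psi_1(x),\qquad y_i=\sigma_i\circ\dots\circ\sigma_1(x).
$$

Discard the points $x$ within distance $r\delta$ of the boundary of their cell, and those for which some $x_{i-1}$ lies in the exceptional set of $\Psi_i$. The discarded set has measure at most $(2dN+1)r\delta$.

For the remaining points, every $y_i$ is farther than $r\delta$ from the boundary of its cell. If $|x_{i-1}-y_{i-1}|\le(i-1)\delta$, these two points lie in the same cell, where $\sigma_i$ is a translation. Hence $|x_i-y_i|\le i\delta$.

With $\delta=\kappa/((2dN+1)r)$, the composed flow is thus $3\kappa$-close to $\sigma$, and its duration is at most $rC_0s\log(N/\delta)$. Replacing $\kappa$ by $\kappa/3$, we arrive at the following statement.

**Theorem 5.** *Suppose that Assumption 3 holds. For every integer $s\ge1$ and every $0<\kappa\le1/2$, every permutation of the $N$-cells is $\kappa$-close to an $(s,M)$-flow of duration at most*

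$$
C\,s\,\log(1/\kappa)\,\log(N/\kappa).
$$

*On the torus, $C=C(d)$ and $M=M(d,s)$. In the cube, $C=C(d,\kappa)$ and $M=M(d,s,\kappa)$.*

## 2. Construction of a switch

We write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{d-2}$, the second variable being absent when $d=2$. A stream function $\psi(x)$ generates the divergence-free field $(\partial_2\psi,-\partial_1\psi,0,\dots,0)$.

The construction uses two basic moves. The first is a small translation inside a box $B$ whose sides are at most $1$. Let $0<\eta<1$ and $v\in\mathbb R^2$ with $|v|\le\eta$. Take a cutoff $\chi$, supported in the points of $B$ at distance at least $\eta$ from $\partial B$, equal to $1$ at those at distance at least $2\eta$, and satisfying $|D^j\chi|\le C_j\eta^{-j}$. If $z$ is the centre of $B$, set

$$
\psi(x)=\chi(x)\big(v_1(x_2-z_2)-v_2(x_1-z_1)\big),\qquad\text{so that}\qquad |D^j\psi|\le C_j|v|\eta^{-j}. \tag{3}
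$$

We call the time-one map of $\psi$ the *shift of $B$ by $v$*. It is the identity outside $B$, and it translates by $(v,0)$ the points of $B$ at distance at least $3\eta$ from $\partial B$.

The second move reproduces a linear hyperbolic map. Let

$$
\Lambda=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad \lambda=3+2\sqrt2,\qquad \tau=(0,\tfrac12),\qquad S=[\tfrac15,\tfrac3{10}]^2 .
$$

The matrix $\Lambda$ is symmetric, has eigenvalues $\lambda^{\pm1}$, and is congruent to the identity modulo $2$. It therefore fixes the four points of $\Pi=\{a\in\mathbb T^2:2a=0\}$, and acts on

$$
P=(\mathbb T^2\setminus\Pi)/(a\sim-a).
$$

This is a sphere with four punctures, of area $1/2$. The squares $S$ and $S+\tau$ embed disjointly in $P$. The next lemma is essentially the construction of [3]; we include the proof to obtain the bounds in (iii).

**Lemma 6.** *There are an embedding $\iota:P\to(0,1)^2$, preserving area and orientation, and a smooth time-dependent stream function with compact support in $(0,1)^2$, with time-one map $F$, such that:*

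* *(i) $F\circ\iota=\iota\circ\Lambda$;*
* *(ii) $\iota$ is a translation on $S$ and on $S+\tau$;*
* *(iii) at points at distance at least $\eta$ from $\Pi$ we have $|D\iota|\le C/\eta$, and at their images $|D^j\iota^{-1}|\le C_j\eta^{-2j}$ for $j\ge1$.*

*Proof.* Near a point of $\Pi$, use oriented orthonormal eigencoordinates $\xi=(r\cos\theta,r\sin\theta)$, and set $I=r^2/4$ and $\varphi=2\theta \bmod 2\pi$. These are coordinates on the corresponding end of $P$, in which the area form is $dI\wedge d\varphi$. Near the puncture, $\Lambda$ is the time-one map of the Hamiltonian

$$
(\log\lambda)\,\xi_1\xi_2=2(\log\lambda)\,I\sin\varphi .
$$

This function is smooth across the circle $I=0$, which its flow preserves.

Attach to each end the collar $-c\le I\le0$, with $c=1/100$. Multiply the Hamiltonian by a function of $I$ that equals $1$ for $I\ge-c/3$ and $0$ for $I\le-2c/3$. This extends $\Lambda$ to an area-preserving diffeomorphism of a compact surface $\Sigma$, equal to the identity near $\partial\Sigma$. The surface $\Sigma$ is a disc with three holes, of area $1/2+8\pi c<1$.

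Embed $\Sigma$ in $(0,1)^2$, preserving orientation, onto a region of the same area. We can arrange that the embedding is a translation near $S$ and near $S+\tau$, and that it preserves area near $\partial\Sigma$. Moser's theorem [12], applied with compact support in the remaining connected region, makes it area-preserving everywhere. Let $\iota$ be its restriction to $P$.

Transport the diffeomorphism of $\Sigma$ to the square and extend it by the identity. The result $F$ is a compactly supported area-preserving diffeomorphism. By the theorems of Smale [15] and Moser [12], it is smoothly isotopic to the identity through such diffeomorphisms. It is therefore generated by a compactly supported stream function.

Finally, $(I,\varphi)$ are smooth coordinates on the image across $I=0$, while $\xi=2\sqrt I\,(\cos\frac\varphi2,\sin\frac\varphi2)$. This gives (iii). ∎

If $d>2$, we multiply the stream function of Lemma 6 by a cutoff in $x''$, compactly supported in $(0,1)^{d-2}$ and equal to $1$ on $Z=[\frac14,\frac34]^{d-2}$. We still call the time-one map $F$. It preserves the region $W=\iota(P)\times Z$. We identify $W$ with $P\times Z$, so that $F$ acts there as $(a,x'')\mapsto(\Lambda a,x'')$.

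We now realize a switch $\sigma_{E,w}$ as in Assumption 3. The constants below may depend on $d$ and $\Omega'$. They do not depend on $E$, $w$, $N$ or $\delta$, and only those with subscript $s$ depend on $s$.

**Step 1: reduction to two fixed cubes.** Fix a small $\ell$, a negative power of $2$, and refine the grid so that $N\ge1/\ell$. Cutting $E$ along the grid of mesh $\ell$ factors the switch into at most $\ell^{-d}$ switches. We may thus assume that $E$ lies in one cube $R$ of side $\ell$.

Choose a grid cube $R+z$, near the centre of the unit cube, at distance at least $\ell$ from both $R$ and $R+w$. Then

$$
\sigma_{E,w}=\sigma_{E,z}\circ\sigma_{E+w,\,z-w}\circ\sigma_{E,z}.
$$

Hence we may also assume that $R$ and $R+w$ are at distance at least $\ell$. If $\ell$ is small enough, all the cubes involved lie in a fixed compact subset of $\Omega$.

Fix a cube $R_0\subset S\times Z$ of side $\ell$. By Lemma 6(ii), $R_0$ and $R_0+\tau$ correspond to two disjoint cubes in $\Omega$. Cutoff translations as in (3), taken in the various coordinate planes, let us move one cube rigidly while the other stays still. Since $d\ge2$, the space of ordered pairs of disjoint cubes of side $\ell$ is connected. So there is a flow $f$ that translates $R$ onto $R_0$ and $R+w$ onto $R_0+\tau$.

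A flow chosen for one pair also serves for all nearby pairs, after two small cutoff translations. By compactness, the duration of $f$ and each $C^j$ norm of its field can be bounded independently of the pair. Conjugating by $f$, we are reduced to exchanging $E$ and $E+\tau$, where $E\subset R_0$ is a union of non-overlapping cubes of side $1/N$.

**Step 2: two coordinates for one particle.** Let $0<\eta\le1/(10N)$, and let $k$ be the least integer with

$$
\varepsilon:=\lambda^{-k}\le\eta^{6s}.
$$

Thus $k\le Cs\log(1/\eta)$. We describe maps of $W$ by their lifts to $\mathbb T^2\times Z$, which commute with $a\mapsto-a$. Along with the position $a\in\mathbb T^2$, we keep track of

$$
b=\Lambda^{2k}a\in\mathbb T^2 .
$$

Decompose $\tau=\tau_++\tau_-$ along the expanding and contracting eigenspaces of $\Lambda$, and set $v_\pm=\lambda^{-k}\tau_\pm$. Then $|v_\pm|\le\varepsilon/2$. Since $\Lambda^{\pm k}\tau\equiv\tau$ modulo $\mathbb Z^2$, we have

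$$
\Lambda^{2k}v_+=\Lambda^k\tau-v_-\equiv\tau-v_-,\qquad
\Lambda^{-2k}v_-=\Lambda^{-k}\tau-v_+\equiv\tau-v_+ . \tag{4}
$$

So a tiny change of either coordinate can change the other by almost exactly $\tau$. Note also that $-\tau\equiv\tau$.

Let $\widehat E$ be the union of $E$, $E+\tau$ and their reflections under $a\mapsto-a$. This set is invariant under $a\mapsto a+\tau$. Let $U$ shift each cube of $E$ and of $E+\tau$ by $v_+$; its lift shifts the reflected cubes by $-v_+$. By (4), at distance at least $3\eta$ from the boundaries of all these cubes,

$$
U:(a,b)\mapsto
\begin{cases}
(a\pm v_+,\ b+\tau\mp v_-)&\text{if }(a,x'')\in\widehat E,\\
(a,b)&\text{otherwise.}
\end{cases} \tag{5}
$$

Next let $Y_0=(0,\frac12)\times(-\frac14,\frac14)$, a rectangle that embeds in $P$, and put $Y=Y_0\cup(-Y_0)$. Let $\Gamma\subset\mathbb T^2$ be the union of the four circles $b_1\in\{0,\frac12\}$ and $b_2=\pm\frac14$. Then $Y$ and $Y+\tau$ partition $\mathbb T^2\setminus\Gamma$.

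Let $V_0$ be the shift of $Y_0\times Z$ by $v_-$, and set

$$
V=F^{-2k}\circ V_0\circ F^{2k}.
$$

By (4), if $b$ and $x''$ are at distance at least $3\eta$ from $\Gamma$ and $\partial Z$ respectively, then

$$
V:(a,b)\mapsto
\begin{cases}
(a+\tau\mp v_+,\ b\pm v_-)&\text{if }b\in Y,\\
(a,b)&\text{otherwise.}
\end{cases} \tag{6}
$$

Both $U$ and $V$ preserve $x''$ and are the identity outside $W$.

**Step 3: the composition $V\circ U\circ V$ performs the switch.** Call a point of $W$ *good* if all of the following distances exceed $4\eta$:

* from $(a,x'')$ to the boundaries of the cubes of $\widehat E$;
* from $b$ to $\Gamma$, and from $x''$ to $\partial Z$;
* from $a$ to $\Pi$.

The cubes of $\widehat E$ have total boundary area at most $CN$, and $a\mapsto b$ preserves measure. Hence the points of $W$ that are not good have measure at most $CN\eta$.

These distances are unchanged when $\tau$ is added to $a$ or to $b$. Apart from such additions, each use of (5) or (6) moves $a$ and $b$ by at most $\varepsilon/2$. Since $3\varepsilon/2\le\eta$, formulas (5) and (6) apply at all three stages to a good point. There are two cases.

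1. If $(a,x'')\notin\widehat E$, the same holds after the first $V$, so $U$ does nothing. The test $b\in Y$ has the same outcome in both applications of $V$. The vector $\tau$ is added to $a$ twice or not at all, and $a$ ends within $2\varepsilon$ of its initial value.
2. If $(a,x'')\in\widehat E$, the same holds after the first $V$, so $U$ adds $\tau$ to $b$. The test $b\in Y$ succeeds in exactly one of the two applications of $V$. The final position is within $2\varepsilon$ of $a+\tau$.

By Lemma 6(iii), the corresponding error in $\Omega$ is at most $C\varepsilon/\eta\le C\eta$. Thus $V\circ U\circ V$ is $CN\eta$-close to the switch.

**Step 4: bounds on the velocity.** The map $V\circ U\circ V$ consists of $8k+3$ moves of unit duration. Of these, $8k$ are $F$ or $F^{-1}$, generated by fixed smooth fields. The other three are shifts, in the case of $U$ on disjoint boxes simultaneously.

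In $\Omega$, the stream function of a shift is $\psi(\iota^{-1}(x'),x'')$, where $\psi$ is given by (3) and is supported at distance at least $\eta$ from $\Pi$. By the chain rule and Lemma 6(iii), its derivatives of order $j+1$ are bounded by $C_j\varepsilon\eta^{-3(j+1)}$. The corresponding field therefore satisfies

$$
\|u\|_{C^j}\le C_j\,\varepsilon\,\eta^{-6j}\le C_j\qquad\text{for }1\le j\le s .
$$

All the moves thus have Lipschitz constants bounded independently of $s$, and $C^s$ norms at most $C_s$. Slowing them down by a fixed factor gives (1), with duration at most $Cs\log(1/\eta)$.

It remains to undo the reductions of Step 1. Conjugation by $f$ multiplies the error by a constant. Composing a bounded number of approximate switches multiplies it by at most $CN$, by the argument preceding Theorem 5. The final error is at most $CN^2\eta$. Choosing $\eta$ to be a small multiple of $\delta/N^2$ completes the construction.

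**Proposition 7.** *Assumption 3 holds for every $d\ge2$, on the torus and in the cube. Hence the conclusion of Theorem 5 holds unconditionally.*

**Remark 8.** On the torus, the choice $\kappa=1/N$ realizes every permutation of the $N$-cells, with accuracy $1/N$, in time $O(s\log^2N)$.

This extends to any measure-preserving map $X:\mathbb T^d\to\mathbb T^d$ of class $C^\alpha$, $0<\alpha\le1$, by an argument of Lax [11]. The matrix $N^d|Q\cap X^{-1}(Q')|$, indexed by pairs of cells, is doubly stochastic. Some permutation $\sigma$ therefore satisfies $X(Q)\cap\sigma(Q)\neq\emptyset$ for all $Q$, and then $|X-\sigma|\le CN^{-\alpha}$. So $X$ is $\kappa$-close to an $(s,M)$-flow of duration $O(s\log^2(1/\kappa))$. We do not know whether the square of the logarithm is needed in these two statements.

## 3. The optimal time of un-mixing

We now fix $0<\kappa\le1/4$ and let $N$ grow.

For the upper bound, let $A$ be a union of $N$-cells. Put $\kappa'=\kappa/8$ and assume $N\ge1/\kappa'$. Some permutation of the cells maps $A$ into the slab $\{0\le x_1\le|A|+1/N\}$. If a flow $\Phi$ is $\kappa'$-close to this permutation, then $|\Phi(A)\setminus H_A|\le4\kappa'$. Since $|\Phi(A)|=|H_A|$, it follows that $|\Phi(A)\triangle H_A|\le\kappa$. By Theorem 5, the class (1) with $M\ge M(d,s,\kappa)$ satisfies

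$$
T(N,\kappa)\le C(d,\kappa)\,s\log N . \tag{7}
$$

Slowing the flow down by a factor independent of $N$ gives the bound $O(\log N)$ under any constraint $\|u\|_{W^{s,p}}\le1$.

For the lower bounds it is enough to work on the torus, since compactly supported fields in the cube extend periodically. Let $H=\{0<x_1<1/2\}$.

Consider first the class (1), with any $M$. Suppose that $T$ is an integer and that every union of $N$-cells of measure $1/2$ can be un-mixed at time $T$. We count how many different sets such flows can un-mix.

Each flow is a composition of $T$ unit-time maps. These are $e$-Lipschitz, and their displacements are bounded in $C^s$ by a constant depending on $d,s,M$. By the entropy estimate of Kolmogorov and Tikhomirov [10], a bounded subset of $C^s(\mathbb T^d;\mathbb R^d)$ can be partitioned into at most $\exp(C\delta^{-d/s})$ classes of diameter $\delta$ in the uniform norm.

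Take $\delta=e^{-T}/100$, and group the flows according to the classes of their $T$ factors. There are at most $\exp(CTe^{dT/s})$ groups. Two flows $\Phi,\Phi'$ in the same group satisfy $\|\Phi-\Phi'\|_\infty\le\delta e^T=1/100$, and hence

$$
|\Phi^{-1}(H)\,\triangle\,\Phi'^{-1}(H)|\le1/25 .
$$

All the sets $A$ un-mixed by one group therefore satisfy $|A\triangle B|\le1/4+1/25<1/3$ for a single measurable set $B$.

Now choose $A$ at random, including each cell independently with probability $1/2$. The variable $|A\triangle B|$ has mean $1/2$ and is a sum of $N^d$ independent terms with values in $[0,N^{-d}]$. By Hoeffding's inequality, it is less than $1/3$ with probability at most $\exp(-N^d/18)$. On the other hand, $|A|=1/2$ with probability at least $1/(N^d+1)$. Consequently

$$
C\,T\,e^{dT/s}\ge\frac{N^d}{18}-\log(N^d+1),
$$

which gives

$$
T\ge s\log N-O(\log\log N). \tag{8}
$$

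Consider next a field with $\|\nabla u(t,\cdot)\|_{L^p}\le C$, where $p>1$. We use the estimate of Crippa and De Lellis [7]. If $\mathcal M$ denotes the maximal operator, then

$$
|u(x)-u(y)|\le C|x-y|\big(\mathcal M|\nabla u|(x)+\mathcal M|\nabla u|(y)\big).
$$

Integrating along trajectories, with $h=e_1/N$, we obtain

$$
\int_{\mathbb T^d}\log\big(1+N|\Phi_T(x+h)-\Phi_T(x)|\big)\,dx\le\log2+C_pT .
$$

Let $A=\{x:\lfloor Nx_1\rfloor\text{ is even}\}$ and suppose that $|\Phi_T(A)\triangle H|\le1/4$. On a set of measure at least $1/2$, exactly one of $\Phi_T(x)$ and $\Phi_T(x+h)$ lies in $H$. The points for which $\Phi_T(x)$ is within $1/16$ of $\partial H$ have measure $1/4$. The integral is therefore at least $\frac14\log(1+N/16)$, and $T\ge c\log N$ for large $N$.

Together with (7) and (8), this determines the order of the un-mixing time.

**Theorem 9.** *Let $d\ge2$ and $0<\kappa\le1/4$. The following statements hold on the torus, and in the cube with no-slip boundary conditions.*

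* *(i) Let $s\ge1$ be real and $1<p\le\infty$. Under the constraint $\sup_t\|u(t,\cdot)\|_{W^{s,p}}\le1$, there are $c,C>0$, depending only on $d,s,p,\kappa$, such that for all large $N$*
$$
c\log N\le T(N,\kappa)\le C\log N .
$$
* *(ii) Let $s\ge1$ be an integer and $M\ge M(d,s,\kappa)$. Under the constraint (1),*
$$
s\ \le\ \liminf_{N\to\infty}\frac{T(N,\kappa)}{\log N}\ \le\ \limsup_{N\to\infty}\frac{T(N,\kappa)}{\log N}\ \le\ C(d,\kappa)\,s .
$$

**Remark 10.** The sets considered in [16] differ from a union of $N$-cells by a set of measure at most $2\kappa$. Since flows preserve measure, the upper bounds of Theorem 9 apply to them with error $5\kappa$.

**Remark 11.** The restriction to finitely many derivatives is necessary. If $\|\nabla u\|_\infty\le1$ and $\|u\|_{C^s}\le M_s$ for all $s$, with any fixed sequence $(M_s)$, then (8) holds for every $s$. In that case $T(N,\kappa)/\log N\to\infty$. Such classes can contain exponential mixers [4], so for them un-mixing an arbitrary set is strictly slower than mixing a slab.
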